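\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{conjecture}[equation]{Conjecture}
\numberwithin{equation}{section}

\def\A{\mathrm{A}}
\def\SS{\mathrm{S}}
\def\PGL{\mathrm{PGL}}
\def\Cr{\mathrm{Cr}}
\def\Aut{\mathrm{Aut}}
\def\Pic{\mathrm{Pic}}
\def\Cl{\mathrm{Cl}}
\def\rk{\mathrm{rk}\,}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\KK{\mathbb{K}}
\def\LL{\mathbb{L}}
\def\O{\mathcal{O}}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{At most five embeddings, or infinitely many}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every field $k$ of characteristic zero, we list the conjugacy classes of subgroups isomorphic to $\A_6$ in the Cremona group $\Cr_3(k)$, and we compute their normalizers. There are at most five classes, unless $k$ contains both $\sqrt5$ and $\sqrt{-3}$. The class is unique exactly when $-1$ is not a sum of four squares in $k$. For $k=\mathbb R$ this proves a conjecture of Cheltsov, Pinardin and Prokhorov.
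\end{abstract}

\maketitle
\tableofcontents

All fields have characteristic zero. Varieties are projective unless stated otherwise.

\section{Introduction}

The space Cremona group $\Cr_3(k)$ consists of the birational self-maps of $\P^3$ over a field $k$. Prokhorov \cite{Pr12} showed that exactly six finite simple non-abelian groups embed in $\Cr_3(\C)$. Cheltsov and Shramov \cite{CS14} found the conjugacy classes of the three largest ones, and recorded a question of Serre, who asked for the normalizers of all these simple subgroups. For the next group by size they obtained

\begin{theorem}[{\cite[Theorem~1.5]{CS14}}]\label{old}
The subgroups of $\Cr_3(\C)$ isomorphic to $\A_6$ form at least five conjugacy classes. Three of these have normalizer $\SS_6$, and one has normalizer $\SS_6*_{\A_6}\SS_6$.
\end{theorem}

The five classes come from $\P^3$, a quadric, the Segre cubic, the Burkhardt quartic and $\P^2\times\P^1$. Further rational quartics acted on by $\A_6$ were studied in \cite{CS16,CKS}. Prokhorov \cite{Pr21} and Fuentes \cite{Fu} studied the almost simple groups with socle $\A_6$ in $\Cr_3(\C)$. Over the real numbers, Cheltsov, Pinardin and Prokhorov proposed

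\begin{conjecture}[\cite{CPP}]\label{conj}
All subgroups of $\Cr_3(\mathbb R)$ isomorphic to $\A_6$ are conjugate.
\end{conjecture}

We determine all the conjugacy classes, and answer Serre's question for $\A_6$, over an arbitrary field $k$. Put $G=\A_6$. The following threefolds appear in the answer.

\begin{example}
Put $p_m=x_1^m+\ldots+x_6^m$, and let $W=\{p_1=0\}$ be the standard representation of $\SS_6$. The space $\P^4=\P(W)$ contains the quadric $\mathcal Q=\{p_2=0\}$, the Segre cubic $\mathcal S=\{p_3=0\}$, and the quartics
$$X_t=\{p_4=tp_2^2\}.$$
The quartic $X_{1/2}$ is a form of the Burkhardt quartic. The variety $\mathcal P$ of lines on $\mathcal Q$ is a form of $\P^3$ over $\Q$.
\end{example}

\begin{example}
Put $k_0=\Q(\sqrt5,\sqrt{-3})$. The group $3.\A_6$ has a faithful three-dimensional representation over $k_0$, so $G$ acts on $\P^2_{k_0}$. This representation preserves a Hermitian form for the extension $k_0/\Q(\sqrt5)$. Its isotropic lines form a threefold $\F$ over $\Q(\sqrt5)$, which becomes the flag variety $\P(T_{\P^2})$ over $k_0$.
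\end{example}

\begin{example}\label{ex:conic}
Suppose that $k_0\subset k$. Put $\LL=k(\P^2)$ and $\KK=\LL^G$. For a smooth conic $C$ over $\KK$, the group $G$ acts on the field $\LL(C)$. We denote an equivariant model of this field by $X_C$. For $C=\P^1_\KK$ one can take $X_C=\P^2\times\P^1$.
\end{example}

Let $s(k)$ be the least number of squares in $k$ whose sum is $-1$, with $s(k)=\infty$ if there is no such sum. Let $(-1,-3)_k$ denote the usual quaternion algebra.

\begin{theorem}\label{main}
The table lists, without repetition, all conjugacy classes of subgroups of $\Cr_3(k)$ isomorphic to $\A_6$, together with their normalizers in $\Cr_3(k)$.
\begin{center}\renewcommand\arraystretch{1.3}\small
\begin{tabular}{|c|c|c|}
\hline
Model & Occurs exactly when & Normalizer\\ \hline
$\mathcal S$ & always & $\SS_6$\\ \hline
$\mathcal Q$ & $s(k)\le4$ & $\SS_6$\\ \hline
$\mathcal P$ & $(-1,-3)_k$ splits & $\SS_6*_{\A_6}\SS_6$ if $\sqrt5\in k$; $\SS_6$ if not\\ \hline
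$X_{1/6}$ & $(-1,-3)_k$ splits & $\SS_6$\\ \hline
$X_{1/2}$ & $\sqrt{-3}\in k$ & $\SS_6$\\ \hline
$\F$ & $\sqrt5\in k$, $\sqrt{-3}\notin k$, $s(k)\le4$ & $\PGL_2(\mathbb F_9)$\\ \hline
$\P^2\times\P^1$ & $k_0\subset k$ & $\big(\A_6\times\PGL_2(\KK)\big)*_{\A_6}\PGL_2(\mathbb F_9)$\\ \hline
$X_C$ & $k_0\subset k$ & $\A_6\times\Aut_\KK(C)$\\ \hline
\end{tabular}
\end{center}
In the last row, $C$ runs over the isomorphism classes of conics over $\KK$ with $C(\KK)=\varnothing$ and $C(\LL)\ne\varnothing$. The set of these classes has cardinality $|k|$.
\end{theorem}

If $(-1,-3)_k$ splits, then $-1=x^2+3y^2$ for some $x,y\in k$, so $s(k)\le4$. Hence we get

\begin{corollary}
The group $\Cr_3(k)$ has a unique conjugacy class of subgroups isomorphic to $\A_6$ if and only if $s(k)>4$. In particular, Conjecture~\ref{conj} holds, and so does its analogue over $\Q$.
\end{corollary}

\begin{corollary}
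The number of classes is finite if and only if $k_0\not\subset k$, and then it is at most five. It equals $1$, $2$, $3$, $4$, $5$ for $\Q$, $\Q(\sqrt{-2})$, the function field of $\mathcal Q$ over $\Q(\sqrt5)$, $\Q(\sqrt{-1})$, $\Q(\sqrt{-3})$, respectively.
\end{corollary}

The proof has a geometric part and an arithmetic part. Over $\bar k$ we find all rational $G$-Mori fibre spaces and the Sarkisov links between them. The general scheme is that of \cite{Pr12,Pr21,CPP,Fu}. The Fano threefolds that are not $\Q$-factorial are handled by equivariant smoothing and the Miyaoka--Yau inequality. The models in each birational class are then organized into a tree, and the normalizer over $k$ is read off from the part of the tree fixed by the Galois group.

The arithmetic part decides which forms are rational over $k$. The difficult case is $X_{1/2}$, which is geometrically rational and has trivial intermediate Jacobian. Here we use the method of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blow-up theorem for quantum cohomology \cite{Ir}. Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} applied this method to standard conic bundles over $\C$ with $|2K_S+\Delta|\ne\varnothing$. Theorem~\ref{irr} is an analogue of a case of their result for conic bundles that become trivial over $\bar k$.

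Section~\ref{s:pre} contains preliminary facts. Sections~\ref{s:fano} and~\ref{s:nongor} treat Fano threefolds, and Section~\ref{s:links} treats Sarkisov links. Sections~\ref{s:burk} and~\ref{s:conic} deal with rationality over $k$. Theorem~\ref{main} is proved in Section~\ref{s:descent}.

\section{Preliminaries}\label{s:pre}

A \emph{$G$-variety} carries a faithful action of $G$, and a \emph{$G$-map} commutes with this action. The conjugacy classes in Theorem~\ref{main} correspond to $k$-rational $G$-threefolds, taken up to birational $G$-maps and $\Aut(G)$. A \emph{$G$-Fano threefold} is a terminal Fano $G$-threefold $X$ with $\rk\Cl(X)^G=1$. Until the end of Section~\ref{s:links} we work over $\C$. The results then hold over any $\bar k$ by the Lefschetz principle.

We take the following facts from \cite{Atlas}. The proper subgroups of $G$ of index less than $30$ are
$$\A_5,\quad F_{36}=\Z_3^2\rtimes\Z_4,\quad \SS_4,\quad F_{18}=\Z_3^2\rtimes\Z_2,$$
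of index $6$, $10$, $15$, $20$. The first three are the maximal subgroups. None of these four groups embeds in $\mathrm{GL}_2(\C)$, and neither does $\A_4$.

The irreducible representations of $G$ are $\mathbf1,\mathbf5,\mathbf5',\mathbf8,\mathbf8',\mathbf9,\mathbf{10}$. Up to $\Aut(G)$, the permutation representations of degree $6$, $10$, $15$, $20$ are
\begin{equation}\label{perm}
\mathbf1+\mathbf5,\qquad \mathbf1+\mathbf9,\qquad \mathbf1+\mathbf5+\mathbf9,\qquad \mathbf1+\mathbf5+\mathbf5'+\mathbf9.
\end{equation}
The faithful irreducible representations of $2.\A_6$ have dimension $4$, $8$ or $10$. An irreducible representation of the Schur cover $6.\A_6$ that is non-trivial on the central $\Z_3$ has dimension divisible by $3$.

A terminal $G$-threefold has no $G$-fixed point, and a smooth irreducible $G$-curve has genus at least $10$ (see \cite[Lemmas~B.2 and~2.10]{CS14}). The orbits on such a curve have length $360/m$ with $m\le5$. A linearized line bundle on it has an invariant rational section, so its degree is divisible by $6$.

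There are four $G$-surfaces isomorphic to $\P^2$, the \emph{Valentiner planes}. Both $\mathrm{Out}(G)$ and $\mathrm{Gal}(k_0/\Q)$ permute them simply transitively. Every smooth rational $G$-surface has a birational $G$-morphism to one of them, and birational $G$-maps between them are biregular (see \cite{DI}). So $G$ is its own normalizer in $\Cr_2(\C)$. The only invariant curve of degree less than $12$ in a Valentiner plane is the smooth \emph{Wiman sextic}.

\begin{lemma}[cf.~\cite{Bel}]\label{surf}
A rational klt $G$-surface $S$ with $-K_S$ big is a Valentiner plane.
\end{lemma}

\begin{proof}
We may replace $S$ by its minimal resolution. Suppose that the morphism $S\to\P^2$ blows up an orbit $\Sigma$. Then $|\Sigma|\ge30$, and there is an invariant effective $\Q$-divisor $D$ on $\P^2$ of degree less than $3$ with multiplicity at least $1$ along $\Sigma$. All coefficients of $2D$ are less than $1$. So its multiplier ideal defines a finite subscheme containing $\Sigma$. Nadel vanishing gives $|\Sigma|\le h^0(\O_{\P^2}(3))=10$, a contradiction.
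\end{proof}

For a terminal threefold $X$ with $-K_X$ nef and big, one has
\begin{equation}\label{c2}
-K_X\cdot c_2(X)=24-\sum\Big(r-\frac1r\Big)\ge0,
\end{equation}
where $r$ runs over the indices in the basket of $X$ (see \cite{Re,KMMT}).

\begin{lemma}\label{basket}
Let $X$ be a non-Gorenstein terminal $G$-threefold with $-K_X$ nef and big. Then its basket consists of $N\in\{6,12,15\}$ points of index $2$. If $N\ne12$, the non-Gorenstein points form one orbit of $N$ points of type $\frac12(1,1,1)$. The stabilizer $G_P$ of a non-Gorenstein point $P$ is as follows.
\begin{itemize}
\item If $N\ne15$, then $G_P\cong\A_5$ lifts to the index one cover. It acts irreducibly on the three odd coordinates, and trivially on the even coordinate if there is one.
\item If $N=15$, then $G_P\cong\SS_4$. An involution in $G_P$ fixes pointwise at most one surface germ through $P$, and such a germ is the image of a plane in $\C^3$. The three involutions in the normal subgroup $\Z_2^2$ do fix such germs.
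\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{c2}, the orbit of $P$ has length $6$, $10$ or $15$. Let $r$ be the index of $P$. A central extension $G_P^\sharp$ of $G_P$ by $\Z_r$ acts faithfully on the tangent space $T$ of the index one cover.

If the length is $6$, then $P$ contributes at most $4$ to the sum in \eqref{c2}. So either $r=2$, or $P$ has type $\frac13(1,1,2)$ or $\frac14(1,1,3)$. The eigenspaces of $\Z_r$ in $T$ have dimensions $3$ and at most $1$ in the first case, and $2$ and $1$ in the others. The commutator subgroup of $G_P^\sharp$ is $\A_5$ or $2.\A_5$. If it had a two-dimensional irreducible summand in $T$, its central involution would be an element of $\Z_r$ with exactly two non-trivial eigenvalues. There is no such element, and the first description follows.

If the length is $10$ or $15$, then $P$ has type $\frac12(1,1,1)$. For $G_P=F_{36}$, the group $\Z_3^2$ lifts to a normal subgroup of $G_P^\sharp$. Its non-trivial characters form orbits of length $4>\dim T$, which is impossible. So $G_P=\SS_4$. This group acts faithfully on $\P(T)$, hence as the octahedral group. Therefore the commutator subgroup of $G_P^\sharp$ is the tetrahedral group, which contains $\mathrm{diag}(1,-1,-1)$. This gives the second description. The remaining assertions follow from \eqref{c2}.
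\end{proof}

\begin{lemma}\label{noflip}
A terminal $G$-threefold with nef and big anticanonical class has no equivariant flipping contraction.
\end{lemma}

\begin{proof}
A connected component $C$ of the flipping locus contains a non-Gorenstein point $P$. All such points have index $2$, so $C\cong\P^1$ by \cite[Theorem~4.2]{KM}. The commutator subgroup of $G_P$ is $\A_4$ or $\A_5$. It acts trivially on $C$, hence faithfully on the normal plane at a general point of $C$. This is impossible.
\end{proof}

A terminal Gorenstein Fano threefold has unobstructed deformations, and it has a smoothing with the same Picard group, index and degree (see \cite{Na,JR}). We need an equivariant version of this fact. The argument follows \cite{NS,Sa}.

\begin{lemma}\label{smoothing}
Let a finite group $\Gamma$ act on a terminal Gorenstein Fano threefold $X$ with $|-K_X|$ free. Suppose that at every singular point $P$ the local equation of $X$ in $T_PX$ can be chosen $\Gamma_P$-invariant. Then $X$ has a smoothing with a fibrewise action of $\Gamma$.
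\end{lemma}

\begin{proof}
Put $\Sigma=\mathrm{Sing}(X)$ and $U=X\setminus\Sigma$. Take a smooth $S\in|-K_X|$ and a log resolution $Y\to X$ with exceptional divisor $E=\bigsqcup E_P$. Put $\mathcal G=\Omega^2_Y(\log(E+S))(-E)$. Then $H^2(Y,\mathcal G)$ is a Hodge graded piece of $H^4(X\setminus S,\Sigma)$, which vanishes because $X\setminus S$ is affine. So the map
$$H^1(U,\mathcal G)\to\bigoplus_P H^2_{E_P}(Y,\mathcal G)$$
is surjective. Since $\mathcal G|_U=T_U(-\log S)$, this map factors through $H^1(U,T_U)=\mathrm{Ext}^1(\Omega_X,\O_X)$ and the $\O_{X,P}$-linear maps $T^1_P\to H^2_{E_P}(Y,\mathcal G)$. The latter are non-zero (see \cite[Theorem~2.2]{NS} and \cite{Sa}), and the modules $T^1_P$ are cyclic. Hence $\mathrm{Ext}^1(\Omega_X,\O_X)$ surjects onto $\bigoplus T^1_P/\mathfrak m_PT^1_P$.

By assumption, this sum contains a $\Gamma$-invariant vector with all components non-zero. Lift it to an invariant first order deformation. The Kuranishi space is smooth, so this vector is tangent to a curve of $\Gamma$-fixed points. The family over this curve has smooth total space, hence smooth general fibre.
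\end{proof}

\section{Fano threefolds}\label{s:fano}

Let $X$ be a $G$-Fano threefold. Put $V=H^0(X,-K_X)$.

\begin{lemma}\label{alpha}
The pair $(X,D)$ is log canonical for every invariant effective $\Q$-divisor $D\equiv-K_X$. In particular, if $B\equiv-bK_X$ is a non-zero invariant effective integral divisor, then $b\ge1$.
\end{lemma}

\begin{proof}
Otherwise $(X,cD)$ is log canonical but not klt for some $c<1$. By \cite[Lemma~2.13]{CS14}, we may assume that its log canonical centres are the translates of one minimal centre $Z$. These are disjoint, so $Z$ is invariant by the connectedness theorem. By Kawamata subadjunction, $Z$ is of Fano type. It is neither a point nor $\P^1$, since $G$ fixes no point. Thus $Z$ is a Valentiner plane by Lemma~\ref{surf}, and $(X,Z)$ is plt.

Near a point $P\in Z$, take the cyclic cover that makes $Z$ Cartier. It is \'etale outside $P$, and the preimage of $Z$ is normal, hence locally irreducible. As $Z$ is smooth, the cover is trivial. So $X$ is smooth along $Z$. The normal bundle $\O(n)$ of $Z$ is ample and linearized, so $n$ is a positive multiple of $3$. We have $-K_X\equiv\frac{n+3}{n}Z$ and $Z\cdot c_2(X)=3+3n$. Now \eqref{c2} shows that $n=3$ and that $X$ is Gorenstein. Then $-K_X^3=72$, whereas a smooth Fano threefold has degree at most $64$.
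\end{proof}

The rest of this section proves

\begin{theorem}\label{gor}
If $X$ is Gorenstein and rational, then up to $\Aut(G)$ it is one of $\P^3$, $\mathcal Q$, $\mathcal S$, $X_{1/2}$, $X_{1/6}$.
\end{theorem}

We use the standard descriptions of Fano threefolds from \cite{IP,Shin}. One has $\rk\Pic(X)\le4$ by \cite{Pr13}. So $G$ acts trivially on $\Pic(X)$, and $\Pic(X)\cong\Z$. If the Fano index is $4$ or $3$, we get $\P^3$ or $\mathcal Q$.

Suppose that the index is $2$. Then $H^0(X,-\frac12K_X)$ is a representation of $2.\A_6$ of dimension at most $7$, on which the centre acts by a scalar. It has no invariants by Lemma~\ref{alpha}, so its dimension is $4$ or $5$. In the first case $X$ is a double cover of $\P^3$ branched in an invariant quartic, which does not exist by \cite[Lemma~3.7]{CS14}. In the second case $X=\mathcal S$.

Now let the index be $1$. Then $-K_X^3=2g-2$ and $\dim V=g+2$, where $2\le g\le10$ or $g=12$. A non-empty base locus of $|-K_X|$ would be a point or $\P^1$ by \cite{Shin}, so this system is free. The anticanonical morphism has degree at most $2$. Hence $V$ is faithful and $g\ge3$.

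If $g=3$, then $X$ is a quartic $X_t$ or the double cover of $\mathcal Q$ branched in $p_4=0$. By \cite{Be13,PS}, rationality forces $X=X_t$ with $t\in\{\frac14,\frac12,\frac16,\frac7{10}\}$. The quartic $X_{1/4}$ is singular along lines. The quartic $X_{7/10}$ has an equivariant small resolution (see \cite{CS16}), so it is not $G$-Fano. It remains to exclude $g\ge4$.

\begin{lemma}
One has $g\ne4$.
\end{lemma}

\begin{proof}
Suppose that $g=4$, so that $V=\mathbf1+W$. If the anticanonical image is a cubic scroll, then its ruling planes are invariant, hence pointwise fixed. This is absurd. So $X$ is a complete intersection
$$p_1=0,\qquad p_2=ay^2,\qquad p_3=cy^3,\qquad (a,c)\ne(0,0).$$
At a singular point the coordinates $x_i$ take exactly two values, and $y\ne0$. The Hessian of $p_3$ on $\{p_1=0,\ p_2=a\}$ at this point is a non-zero multiple of the difference of the sums of squares over the two groups of coordinates. So the point is a node. The ratio $c^2/a^3$ equals $\frac8{15}$, $\frac1{12}$ or $0$, according to the sizes of the groups. The nodes thus form one orbit, of length $6$, $15$ or $20$. In each case the stabilizer preserves the local equation and acts on the tangent space with determinant $1$. So the middle cohomology of the Milnor fibres is one of the representations \eqref{perm}.

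Let $T$ be the tangent space to the intermediate Jacobian $J$ of a resolution of $X$. If $X$ is smooth, the conormal and Euler sequences give
$$T=\mathrm{Sym}^2V-\mathbf1=\mathbf1+2W+\mathbf9,$$
as in \cite{Be12}. If $X$ is nodal, vary $c$. The vanishing cycle sequence shows that $T=\mathbf1+2W+\mathbf9-R$, where $R$ is the kernel of the map from the middle cohomology of the Milnor fibres to $H^4(X)$. Here $R$ contains $W$ at most once, and it contains $\mathbf1$ because $\rk\Cl(X)^G=1$. In both cases $W$ occurs in $T$ more often than $\mathbf1$.

Since $X$ is rational, $J$ is a product of Jacobians of curves, which are permuted by $G$. On an invariant factor the action comes from the curve, by the Torelli theorem. If it is faithful, the genus is at least $10$. An involution then has trace at least $2$ on the holomorphic differentials, since it has trace $1$ on each of $\mathbf1$, $W$, $\mathbf9$. This contradicts the Lefschetz formula. So invariant factors contribute only trivial summands to $T$.

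The other factors contribute representations induced from irreducible representations $\tau$ of $\A_5$, $F_{36}$ or $\SS_4$, of dimension at most $3$, $2$ or $1$, respectively. If $\tau$ is non-trivial, the induced representation contains $\mathbf{10}$ or $\mathbf5+\mathbf5'$. So $\tau$ is trivial. By \eqref{perm}, the representation $W$ cannot occur more often than $\mathbf1$, a contradiction.
\end{proof}

\begin{lemma}\label{noinv}
One has $g\notin\{5,9\}$. If $g\in\{6,8\}$, then $V$ contains neither $\mathbf1$ nor $\mathbf9$.
\end{lemma}

\begin{proof}
For dimension reasons, it suffices to show that $V^G=0$ when $g\in\{5,6,8,9\}$. Otherwise take a general invariant $S\in|-K_X|$. By Lemma~\ref{alpha}, the pair $(X,S)$ is log canonical, and the components of $S$ form one orbit. If $g\ne6$, their number divides $8$, $14$ or $16$, so $S$ is irreducible. If $g=6$, then $\dim V^G\ge3$, and $S$ is irreducible by Bertini's theorem and Lemma~\ref{alpha}.

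On the minimal resolution $\tilde S$ of the normalization of $S$, adjunction gives a reduced invariant effective divisor $D\sim-K_{\tilde S}$. Suppose that $D\ne0$. If $\tilde S$ is rational, we obtain an invariant cubic in a Valentiner plane. Otherwise $\tilde S$ is birationally ruled over a curve with a faithful action of $G$. But a horizontal component of $D$ has genus at most $1$. Both cases are impossible.

Thus $D=0$, and $\tilde S$ is a K3 surface with a symplectic action of $G$. The subgroup $\Z_3^2$ has no fixed point on it. Cutting twice by semi-invariant rational sections, we see that every linearized line bundle on $\tilde S$ has square divisible by $3$. So $3$ divides $2g-2$, a contradiction.
\end{proof}

\begin{lemma}
One has $g\notin\{6,7,8,10,12\}$.
\end{lemma}

\begin{proof}
For these genera $X$ has at most $29$ singular points, by the bound $|\mathrm{Sing}(X)|\le19+h^{1,2}$ of \cite{Na}, where $h^{1,2}$ refers to a smoothing. So a singular point $P$ has stabilizer $\A_5$, $\SS_4$, $F_{18}$ or $F_{36}$. The local equation is semi-invariant, with non-zero quadratic part. Let $\varepsilon$ be its character.

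For the first three groups, a faithful four-dimensional representation has no semi-invariant quadric with non-trivial character. So $\varepsilon=1$. For $F_{36}$, an element of order $4$ cyclically permutes eigencoordinates $y_1,\ldots,y_4$ of $\Z_3^2$, and the quadric is $y_1y_3\pm y_2y_4$. Hence either $\varepsilon=1$, or $\varepsilon=\det$ has order $2$. In the latter case $F_{36}$ acts trivially on the fibre of $-K_X$ at $P$, so $V$ contains $\mathbf1$ or $\mathbf9$.

A subgroup $\A_5$ has no elements of order $4$. So by Lemma~\ref{smoothing} it acts on a smoothing $X'$ of $X$. If $g=7$, then $\Aut(X')$ acts faithfully on a curve of genus $7$, and if $g=10$, on an abelian surface (see \cite[Theorem~1.1.1 and \S4.3]{KPS}). Neither is possible for $\A_5$. Indeed, the Riemann--Hurwitz equation $132=120h+30a+40b+48c$ has no solution in non-negative integers, and $\A_5\not\subset\mathrm{GL}_2(\C)$.

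If $g\in\{6,8\}$, then Lemmas~\ref{noinv} and~\ref{smoothing} allow us to replace $X$ by a smooth $G$-threefold. If $g=12$, then $X$ has at most one singular point by \cite[Theorem~1.3]{Pr16}, so it is smooth. The Mukai bundle on $X$ is unique (see \cite{BKM}). So $G$ acts projectively on its space of sections $U$, and preserves the space $N\subset\Lambda^2U$ of skew forms vanishing on $X$. For $g=6$, $8$, $12$, respectively,
$$(\dim U,\dim N)=(5,2)\text{ or }(5,3),\qquad(6,5),\qquad(7,3).$$
Up to $\Aut(G)$, this forces $U=W$, $U=\mathbf1+W$ and $U=\mathbf1+\mathbf1+W$. Since $\Lambda^2W=\mathbf{10}$, the space $N$ exists only for $g=8$, and then $N=\mathbf1\wedge W$. This subspace cuts out a six-dimensional subvariety of $\mathrm{Gr}(2,6)$ instead of a threefold.
\end{proof}

Theorem~\ref{gor} is proved.

\section{Non-Gorenstein points}\label{s:nongor}

Let $X$ be a non-Gorenstein $G$-Fano threefold, and let $N$ be as in Lemma~\ref{basket}. Put $d=-K_X^3$ and $V=H^0(X,-K_X)$. The Riemann--Roch formula of \cite{Re} gives
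\begin{equation}\label{RR}
\dim V=\frac d2+3-\frac N4,\qquad h^0(-2K_X)=\frac{5d}2+5-\frac N4.
\end{equation}
By Lemma~\ref{alpha}, the equivariant $\alpha$-invariant of $X$ exceeds $\frac34$. So $X$ is K\"ahler--Einstein (see \cite{Zh,LXZ}). Therefore $3d\le-8K_X\cdot c_2(X)$, and equality holds only if $X$ is a quotient of $\P^3$ by a finite group acting freely in codimension one (see \cite[Theorem~B]{DGP} and \cite[Theorem~1.3]{GKP}). By \eqref{c2}, this inequality reads
\begin{equation}\label{MY}
d\le64-4N.
\end{equation}

\begin{lemma}\label{N12}
One has $N\ne12$. If $N=6$, then $V^G=0$ and $\dim V\ge8$.
\end{lemma}

\begin{proof}
Let $N\in\{6,12\}$, and let $P$ be a non-Gorenstein point. On the index one cover at $P$, the sections of $-K_X$ are odd functions. The irreducible representations of $\A_5$ of dimension $1$, $4$, $5$ first occur among odd polynomials on $\C^3$ in degree $15$, $3$, $5$, respectively.

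Suppose that $V$ has a summand of dimension $1$ or $5$. If it stays irreducible under $G_P$, all its sections vanish to order at least $5$ on the cover. Otherwise it is spanned by an orbit of six sections. One of them vanishes to order at least $15$, and the others to order at least $3$. In both cases averaging gives an invariant $\Q$-divisor $D\equiv-K_X$ of order at least $5$ at a point of the three-dimensional cover. This contradicts Lemma~\ref{alpha}.

Since $V\ne0$ by \eqref{RR}, we get $\dim V\ge8$. If $N=12$, then $d\ge16$, so \eqref{MY} is an equality. Then $X$ is a quotient of $\P^3$ by a group of order $4$ acting freely in codimension one. An involution of $\P^3$ fixes a line, so $X$ is singular along a curve. This is impossible.
\end{proof}

\begin{lemma}
One has $N\ne15$.
\end{lemma}

\begin{proof}
Suppose that $N=15$. Then $d\in\{\frac32,\frac72\}$ by \eqref{RR} and \eqref{MY}. For each of the $45$ involutions $\sigma\in G$, let $R_\sigma$ be the union of the surfaces that $\sigma$ fixes pointwise. These divisors are non-zero by Lemma~\ref{basket}, and no two have a common component. As $2K_X$ is Cartier and the singularities are isolated, $K_X^2\cdot R_\sigma\ge\frac12$. Along $R_\sigma$, the involution $\sigma$ acts on the fibres of $-K_X$ by $-1$.

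If $d=\frac72$, then $V$ is spanned by an invariant section, which vanishes on every $R_\sigma$. This gives $d\ge\frac{45}2$, which is absurd. So $d=\frac32$. Put $L=-2K_X$. Then $L^3=12$ and $h^0(L)=5$.

Suppose that $G$ acts trivially on $H^0(L)$. The map to $\P^4$ given by $|L|$ is constant on orbits. It is not generically finite, as $360>12$. If its image is a curve, this curve has degree at least $4$, and the fibres contradict Lemma~\ref{alpha}. If the image is a surface, it has degree at least $3$. A general fibre is then an invariant curve of $L$-degree at most $4$. Its components are $G$-curves, so their degrees are divisible by $6$, a contradiction.

So we may assume that $H^0(L)=W$. Let $D_{ij}$ be the divisor of $x_i-x_j$. It contains $R_\sigma$ for each of the six involutions $\sigma$ that swap $i$ and $j$. Since $K_X^2\cdot D_{ij}=3$, it is the sum of these six divisors.

Let $P$ be a non-Gorenstein point. Note that the image of a single plane in $\C^3$ is not Cartier at $P$. Suppose that $G_P$ preserves the partition $12|34|56$. Then $W$ has no one-dimensional $G_P$-summand, so $P\in D_{13}$. But $(13)(24)$ is the only involution in $G_P$ that swaps $1$ and $3$. So $D_{13}$ is not Cartier, which is absurd.

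Hence we may assume that $G_P$ preserves $\{5,6\}$. Then $R_{(12)(34)}$ and $R_{(13)(24)}$ pass through $P$. So does $R_{(12)(56)}$, because $D_{12}$ is Cartier. The last two surfaces meet in a curve fixed pointwise by a dihedral group of order $8$. Every character of this group occurs in $W$ at most once, so the sections of $L$ are proportional on this curve. Since $L$ is ample, the curve contains a base point of $|L|$. The orbit of this point has length $15$ or $45$.

As $L^3=12$, the base locus must contain a curve. This curve lies in all $15$ divisors $D_{ij}$, so it is fixed pointwise by at least eight involutions. They generate a subgroup of index less than $30$, which cannot act faithfully on the normal plane. This contradiction proves the lemma.
\end{proof}

The next proof uses a reduction due to Alexeev \cite{Al}, followed by a two-ray game as in \cite{Ta}.

\begin{lemma}\label{N6}
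The threefold $X$ is $G$-birational to a Gorenstein $G$-Fano threefold, or to a $G$-Mori fibre space over a curve or a surface.
\end{lemma}

\begin{proof}
Suppose not. We know that $N=6$. The system $\M=|-K_X|$ is mobile by Lemma~\ref{alpha}.

Assume that $(X,\M)$ is not canonical. On an equivariant terminal modification of this pair we have $K+\M+B\sim0$, where $B\ne0$ is an invariant effective integral divisor. The equivariant $(K+\M)$-MMP ends with a $G$-Mori fibre space on which $B$ is relatively ample. By assumption it is a $G$-Fano threefold. There $B\equiv-bK$ with $0<b<1$, contrary to Lemma~\ref{alpha}. So $(X,\M)$ is canonical.

Let $Y\to X$ be the blow-up of the six non-Gorenstein points, with exceptional divisor $E$. Put $H=-K_Y$. At each of these points some section in $V$ has a non-zero linear part. By irreducibility all linear forms occur, so $|H|$ is free along $E$. Hence $H$ is a nef Cartier divisor, and
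$$H^3=2\dim V-6\ge10,\qquad H^2\cdot E=6,\qquad H\cdot E^2=-12.$$
An invariant effective divisor with no components in $E$ is proportional to $H-bE$, where $b\le1$ by Lemma~\ref{alpha}. So it meets $H^2$ positively. Thus the second $G$-extremal contraction of $Y$ is not a crepant divisorial one.

After a possible flop, we therefore reach a divisorial contraction $Y^+\to X'$ onto a $G$-Fano threefold, which again has $N=6$. Since $Y^+$ is Gorenstein, it contains the six divisors of discrepancy $\frac12$ over $X'$. So $Y^+\to X'$ is the blow-up of the six points. Its exceptional divisor $E'$ satisfies $H^2\cdot E'=6$ and $H\cdot E'^2=-12$, and these numbers are unchanged by the flop. As $E'\not\equiv E$, we get
$$E+E'\equiv\frac{12}{H^3}H$$
on $Y$. Intersecting with a line in $E$ shows that the coefficient is an integer. So $E+E'\sim H$, which contradicts $V^G=0$.
\end{proof}

The only $G$-del Pezzo fibration over $\P^1$ is $\P^2\times\P^1$, by Prokhorov's theorem \cite[Theorem~B.1]{CS14}. So Theorem~\ref{gor} and Lemma~\ref{N6} give

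\begin{corollary}\label{list}
Up to $\Aut(G)$, every rational $G$-threefold is $G$-birational to $\P^3$, $\mathcal Q$, $\mathcal S$, $X_{1/2}$, $X_{1/6}$, or a $G$-conic bundle.
\end{corollary}

\section{Sarkisov links}\label{s:links}

A birational $G$-map between $G$-Mori fibre spaces is a composition of Sarkisov links (see \cite{Co95}). Each link is a two-ray game over a point, a curve or a surface. In a link over a point, one of the threefolds of invariant Picard rank $2$ has nef and big anticanonical class. By Lemma~\ref{noflip}, they all do.

By \cite[Theorem~1.24]{CS14}, the space $\P^3$ is $G$-birationally rigid, while $\mathcal Q$ and $\mathcal S$ are $G$-birationally superrigid. The quartics $X_{1/2}$ and $X_{1/6}$ are nodal $G$-Fano threefolds by \cite[\S5]{CKS}.

\begin{lemma}[{cf.~\cite[Theorem~1.20]{CS14}}]
The quartics $X_{1/2}$ and $X_{1/6}$ are $G$-birationally superrigid.
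\end{lemma}

\begin{proof}
Let $X$ be one of them, and let $f\colon Y\to X$ be the first extraction of a link. Then $-K_Y$ is nef and big. If the centre of $f$ is a curve $Z$, then $0<K_Y^2\cdot f^*\O(1)=4-\deg Z$. But $\P(W)$ has no invariant curve of degree at most $3$.

So the centre is an orbit $\Sigma$, with $|\Sigma|\ge6$. For divisible $n$, the system $\M=f_*|-nK_Y|$ has base locus $\Sigma$, and $(X,\frac1n\M)$ is not terminal there. Hence $\M$ vanishes to order at least $n$ at each point of $\Sigma$ (for nodes, see \cite[Theorem~3.10]{Co00}). Intersecting three general members gives $4n^3\ge6n^3$.
\end{proof}

\begin{lemma}\label{weak}
Let $\pi\colon Y\to S$ be a $G$-Mori conic bundle such that $Y$ is rational and $-K_Y$ is nef and big. Then $S=\P^2$, and $Y$ is $\P^2\times\P^1$, $\F$ or $\P(\O\oplus\O(3))$.
\end{lemma}

\begin{proof}
The surface $S$ is of Fano type, so $S=\P^2$ by Lemma~\ref{surf}. The groups $\A_5$ and $\SS_4$ fix no point of $S$, so $Y$ is Gorenstein by Lemma~\ref{basket}. Thus $\pi$ is a flat conic bundle. Its discriminant $\Delta$ satisfies $12-\deg\Delta=K_Y^2\cdot\pi^*\O(1)>0$. If $\Delta$ is the Wiman sextic, then $\pi$ is standard, as $G$ has no subgroup of index $2$. Then $Y$ is irrational by \cite[Th\'eor\`eme~4.9]{Be77}.

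So $Y=\P(\E)$, where $\E$ is a $6.\A_6$-linearized bundle of rank $2$ with $c_1\in\{0,-1\}$. We use the basic facts on such bundles from \cite{OSS}. Since $-K_Y^3=54+2c_1^2-8c_2>0$, we have $c_2\le6$. Since $-K_Y$ is nef, the degrees of the two summands of $\E$ on any line $\ell$ differ by at most $3$. The centre of $6.\A_6$ acts on $\E$ by scalars. Taking determinants, we see that the central $\Z_3$ acts trivially on $\E(m)$ exactly when $m\equiv c_1\bmod3$.

Suppose that $H^0(\E)\ne0$ and $\E\not\cong\O^2$. Take the largest $a$ with $H^0(\E(-a))\ne0$. Then $2a-c_1\le3$, and the section is unique up to scaling. Its zero scheme is invariant, of length $c_2-ac_1+a^2\le8$, hence empty. So $\E=\O(a)\oplus\O(c_1-a)$, and $3$ divides $2a-c_1$. This gives $\P(\O\oplus\O(3))$.

Now suppose that $H^0(\E)=0$. Then $\E$ is stable and $c_2>0$. If $c_1=0$, then $3$ divides $\chi(\E(-1))=-c_2$. The jumping lines form an invariant curve of degree $c_2$ in the dual plane, so $c_2=6$. If $c_1=-1$, then $3$ divides $\chi(\E)=1-c_2$. The value $c_2=1$ gives $T_{\P^2}(-2)$, that is, $Y=\F$.

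It remains to exclude $(c_1,c_2)=(0,6)$ and $(-1,4)$. Put $A=H^1(\E(c_1))$ and $B=H^1(\E(c_1-1))$. Then $\dim A=4$, while $\dim B$ is $6$ or $3$, respectively. Consider the multiplication map
$$A^\vee\otimes H^0(\O(1))\to B^\vee.$$
The $2.\A_6$-representation $A$ is trivial or irreducible. In the second case the tensor product is irreducible, since $\mathrm{End}(A)=\mathbf1+\mathbf5+\mathbf{10}$ and $\mathrm{End}(H^0(\O(1)))=\mathbf1+\mathbf8$, up to $\Aut(G)$. In either case the kernel has the form $A'\otimes H^0(\O(1))$. Counting dimensions gives $\dim A'\ge2$ for $c_1=0$, and $\dim A'\ge3$ for $c_1=-1$. On the other hand, $A'$ is killed by the equation of a line $\ell$, so $\dim A'\le h^1(\E(c_1)|_\ell)$. This number is $0$ for $c_1=0$, and at most $2$ for $c_1=-1$, a contradiction.
\end{proof}

Let $X$ be a rational $G$-conic bundle. Define a graph $\mathcal T$ as follows. Its vertices are the invariant subfields of $\C(X)$ that define rational conic fibrations over surfaces. Its edges are the equivariant models of $\C(X)$ isomorphic to the flag variety. Each edge joins the vertices given by its two projections.

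\begin{theorem}\label{tree}
The graph $\mathcal T$ is a tree.
\end{theorem}

\begin{proof}
To the del Pezzo fibration $\P^2\times\P^1\to\P^1$ we assign the vertex given by the projection to $\P^2$. Links over a surface preserve the vertex. So do links over a curve: by Lemma~\ref{surf} all the generic fibres in such a link are Valentiner planes, and the link identifies them. The second contraction of $\P(\O\oplus\O(3))$ is crepant and divisorial, so it gives no link. By Lemma~\ref{weak}, a link over a point that starts from a fibration exchanges the projections of $\P^2\times\P^1$ or of $\F$. Hence $\mathcal T$ is connected.

Fix one vertex, and let $\M$ be the net that defines the corresponding map to a Valentiner plane. For a vertex $v$, let $d(v)$ be the degree of $\M$ on its generic fibre. Consider an edge $\F$ from $v$ to $v'$, with projections $\pi_1$, $\pi_2$ and classes $H_i=\pi_i^*\O(1)$. Then $\M\sim aH_1+bH_2$, where $b=d(v)$ and $a=d(v')$. The class $H_1+H_2$ is $G$-linearizable, while the class of $\M$ is not. So $a\ne b$. It now suffices to show that at most one edge at $v$ has $a<b$. Indeed, on a cycle, a vertex with maximal $d$ would have two such edges.

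Let $a<b$. Suppose that $\M$ has multiplicity at least $b/2$ along a curve not contracted by $\pi_1$, and let $Z$ be the orbit of this curve. Since $\M^2\cdot H_i<3b^2$, we get $H_i\cdot Z<12$ for $i=1,2$. So both projections map $Z$ isomorphically onto Wiman sextics. A smooth plane sextic has a unique $g^2_6$. Thus a Valentiner plane is $G$-isomorphic to its dual, which is false.

Hence the pair $(\F,\frac2b\M)$ is terminal outside finitely many fibres of $\pi_1$. Moreover, $K_\F+\frac2b\M$ is trivial over $\P^2$. By the negativity lemma, two such models over the same plane are isomorphic in codimension one. They are Fano varieties, so they coincide.
\end{proof}

\section{Burkhardt quartic}\label{s:burk}

We return to an arbitrary field $k$. The main step of this section is

\begin{theorem}\label{irr}
Let $S$ be obtained from $\P^2_k$ by a sequence, possibly empty, of blow-ups of $k$-points. Let $f\in H^0(S,-2K_S)$ define a smooth curve $\Delta$ whose components are geometrically irreducible. If $a\in k$ is not a square, then the conic bundle $y^2-az^2=fw^2$ over $S$ is not $k$-rational.
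\end{theorem}

For $S=\P^2$ this also follows from the method of Benoist and Wittenberg \cite{BW}. In our main application all components of $\Delta$ are rational, and the intermediate Jacobian gives no obstruction.

We may assume that $k$ is finitely generated, so that $k\subset\C$. Let $X$ be a smooth geometrically rational threefold over $k$. Its even cohomology is spanned by algebraic cycles. So the Galois group acts on it, preserving the cup product, the Chern classes and the Gromov--Witten invariants. Let $H(X)$ be the invariant part of $H^{\mathrm{ev}}(X_\C,\C)$.

Consider the big quantum product $\star_t$ for $t\in H(X)$, and identify the Novikov monomials $q^\beta$ and $q^{\beta'}$ whenever $\beta$ and $\beta'$ agree on $\Pic(X)$. Then $H(X)$ is closed under $\star_t$. This gives a commutative algebra $\mathcal A(X)$ over the algebraic closure of the field generated by the structure constants.

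\begin{lemma}[cf.~\cite{KKPY}]\label{atoms}
If $X$ is $k$-rational, then every local factor of $\mathcal A(X)$ has dimension at most $2$.
\end{lemma}

\begin{proof}
The algebra $\mathcal A(\P^3)$ is semisimple. By weak factorization over $k$ (see \cite{AKMW}), it suffices to show that the property holds for $X$ if and only if it holds for a blow-up $\varphi\colon Y\to X$. Here the centre $Z$ is smooth and irreducible over $k$, of codimension $r\in\{2,3\}$. Let $E$ be the exceptional divisor.

Iritani's theorem \cite[Theorems~1.1 and~5.18]{Ir} says the following. Substitute $q^{\varphi_*\beta}u^{-E\cdot\beta}$ for the Novikov monomials of $Y$. Then there is a formally invertible change of variables
$$H^*(Y)\to H^*(X)\oplus H^*(Z)^{\oplus(r-1)},$$
defined over $\C((u^{-1/(r-1)}))[[q]]$, whose differential is an isomorphism of big quantum algebras. This change of variables is uniquely reconstructed from the Gromov--Witten invariants of $X$ and $Z$, the restriction to $Z$, and the Chern classes of the normal bundle \cite[\S5.8]{Ir}. Hence its even part commutes with the Galois group (compare \cite{KKPY} and \cite[Theorem~5.2]{Fay}), and we may restrict it to invariant classes.

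The substitutions are injective on the rings generated by the structure constants. For $Y$ this holds because $\varphi_*\beta$ and $E\cdot\beta$ determine $\beta$ on $\Pic(Y)$. For $X$, the coefficient of $q^\beta$ in an element of this ring is $e^{\beta\cdot t}$ times a polynomial in the coordinates on $H^4\oplus H^6$. Modulo $q$, the substitution translates these coordinates and then makes an invertible formal change. So the terms of lowest order in $q$ survive.

Thus, over a common field extension, $\mathcal A(Y)$ is the product of $\mathcal A(X)$ and $r-1$ further algebras. Each of these has the dimension of the invariant even cohomology of $Z$, which is at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{irr}]
Let $\pi\colon X\to S$ be the conic bundle. It is a smooth threefold. Put $L=-K_S$, and let $\xi$ be the class of $\{w=0\}$. Then $c_1(X)=\xi+L$. Also $\xi(\xi+L)=0$, since $w$ and $y$ have no common zero on $X$. Over each component of $\Delta$, the Galois group exchanges the two components of the preimage. Hence $H(X)$ is a free module over $H^*(S)$ with basis $1,\xi$.

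By the unit and divisor axioms, we may take $t\in H^4\oplus H^6$. By homogeneity, we may replace $q^\beta$ by $q^{\pi_*\beta}$. Neither step changes the dimensions of the local factors. The structure constants now lie in the complete local ring $\Lambda$ of series in the monomials $q^bt^m$, where $b$ is an effective class on $S$. Let $\mathfrak m$ be its maximal ideal, and put $A=H(X)\otimes\Lambda$.

Modulo $\mathfrak m$, only curves in the fibres of $\pi$ contribute, so multiplication by $H^*(S)$ is classical. The components of singular fibres have normal bundle $\O\oplus\O(-1)$ and $\xi$-degree $1$. They sweep out $\pi^*\Delta=2L$. Through a general point there is one fibre, of $\xi$-degree $2$. Therefore $\xi\star\xi=-L\xi+2L+4$ modulo $\mathfrak m$, and
$$A/\mathfrak mA=H^*(S)[\xi]\big/\big((\xi-2)(\xi+L+2)\big).$$
By Hensel's lemma, the factor on which $\xi+L=-2$ lifts to a factor $A_-$ of $A$. Its rank is $\dim H^*(S)\ge3$. By Nakayama's lemma, it is generated by a basis $D_1,\ldots,D_\rho$ of $\Pic(S)$.

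Let $e=c_1(X)+\sum(1-j)t_{2j}$ be the Euler element, where $t_{2j}$ is the component of $t$ in $H^{2j}$. In $A_-$ we can write
\begin{equation}\label{euler}
e=-2+P(D_1,\ldots,D_\rho),
\end{equation}
where the polynomial $P$ has all its coefficients in $\mathfrak m$.

Fix an ample class $\omega$ on $S$. The rule $q^bt^m\mapsto q^bt^ms^{\omega\cdot b+|m|}$ embeds $\Lambda$ in the field $\Omega$ of Puiseux series in $s$ over $\overline{\C(q,t)}$. Let $v$ be the valuation of $\Omega$. The derivation $\partial_i\colon q^b\mapsto(D_i\cdot b)q^b$ extends coefficientwise to $\Omega$, and it does not decrease $v$.

Flatness of the quantum connection gives
$$\partial_i(e\star)=D_i\star{}+[D_i\star,\mu],$$
where $\mu$ is the grading operator. Let $\chi\colon A_-\to\Omega$ be a homomorphism of $\Lambda$-algebras, and let $\Pi$ be the projector onto the corresponding local factor of $A\otimes\Omega$. Multiply the identity by $\Pi$ and take traces. The commutator contributes nothing, because $\Pi$ commutes with $D_i\star$. The trace of $(\partial_i\Pi)(e\star)$ also vanishes, because $\partial_i\Pi$ maps the image of $\Pi$ to its kernel and the kernel to the image. We obtain
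$$\partial_i\chi(e)=\chi(D_i).$$

Suppose that there are two distinct homomorphisms $\chi$ and $\chi'$. Then $\delta=\min_iv\big(\chi(D_i)-\chi'(D_i)\big)$ is finite. The last identity gives $\delta\ge v\big(\chi(e)-\chi'(e)\big)$. On the other hand, the values of $\chi$ and $\chi'$ are integral over $\Lambda$, so \eqref{euler} gives $v\big(\chi(e)-\chi'(e)\big)>\delta$. This contradiction shows that $A_-\otimes\Omega$ is local. Now apply Lemma~\ref{atoms}.
\end{proof}

\begin{corollary}\label{burk}
The quartic $X_{1/2}$ is $k$-rational if and only if $\sqrt{-3}\in k$.
\end{corollary}

\begin{proof}
We use an explicit form of the parametrization of the Coble fourfold from \cite{CKS}. For $(\alpha,\beta)\in\P^2\times\P^2$, let the six coordinates $x_j$ be
$$\alpha_i\beta_i-\tfrac13(\alpha\cdot\beta)\pm(\alpha\times\beta)_i,\qquad i\in\Z/3.$$
Expanding, one finds $p_1=0$, $p_2=2I$ and $p_4-\frac14p_2^2=J^2$, where
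$$I=(\alpha\cdot\alpha)(\beta\cdot\beta)+\sum\alpha_i^2\beta_i^2-\tfrac43(\alpha\cdot\beta)^2,\qquad J=\sum(\alpha_{i-1}^2-\alpha_{i+1}^2)\beta_i^2.$$
The map to $\P^4$ has four simple base points, so its degree is $6-4=2$. Hence $(x,J)$ maps $\P^2\times\P^2$ birationally onto the double cover $J^2=p_4-\frac14p_2^2$. The divisor $J=\frac12p_2$ on this cover is isomorphic to $X_{1/2}$. Thus $X_{1/2}$ is birational over $\Q$ to the irreducible divisor $I=J$, that is, to
$$3\sum(\alpha_i^2+\alpha_{i+1}^2)\beta_i^2-2(\alpha\cdot\beta)^2=0.$$

This quadratic form in $\beta$ has determinant $-9f$, where
$$f=(\alpha_0^2-\alpha_1^2)(\alpha_1^2-\alpha_2^2)(\alpha_0^2-\alpha_2^2).$$
At $\alpha=(1,1,c)$ its leading $2\times2$ minor is $12c^2$. By symmetry, the Brauer class of the conic has residue $-3$ along each of the six lines $f=0$. So it differs from $(-3,f)$ by a constant class. At $\alpha=(0,1,2)$ both classes equal $(-3,-1)$. Therefore $X_{1/2}$ is birational to $y^2+3z^2=fw^2$, which is rational if $\sqrt{-3}\in k$.

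Blow up the four triple points of $f=0$. The six lines and the four exceptional curves form a member of $|-2K|$ with $15$ nodes. After blowing up these nodes, it becomes a disjoint union of ten smooth curves, still in $|-2K|$. If $\sqrt{-3}\notin k$, then Theorem~\ref{irr} applies.
\end{proof}

\section{Conic bundles}\label{s:conic}

In this section $k_0\subset k$, and we use the notation of Example~\ref{ex:conic}.

\begin{lemma}\label{XC}
The threefold $X_C$ is $k$-rational if and only if $C(\LL)\ne\varnothing$.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. Suppose that $X_C$ is $k$-rational. Let $\alpha\in\mathrm{Br}(\LL)$ be the class of $C_\LL$, and let $\Delta\subset\P^2$ be its ramification curve. We first show that $\deg\Delta<12$, following Sarkisov \cite{Sar} (cf.~\cite[\S4]{BP}).

Take a smooth model $Y$ of $X_C$ on which the conic fibration over $\P^2$ and a birational map $h$ to $\P^3$ are both regular. Choose an ample $\Q$-divisor close to $h^*\O(1)$, and let $A$ be its multiple of degree $2$ on the generic conic. Then $K_Y+A$ is negative on the preimage of a general line in $\P^3$, so it is not pseudo-effective. The MMP over $\P^2$ with scaling of $A$ ends with a Mori conic bundle $\pi\colon Y_1\to S_1$. On it $K_{Y_1}+A_1\equiv\pi^*B$, where $B$ is not pseudo-effective. If $\Delta_1$ is the discriminant, then
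$$4B\equiv\pi_*(A_1^2)+4K_{S_1}+\Delta_1.$$
Since $A_1$ is mobile, $4K_{S_1}+\Delta_1$ is not pseudo-effective.

Choose a smooth $G$-surface $\tilde S$ dominating $S_1$, on which the ramification curve $\tilde\Delta$ of $\alpha$ has normal crossings. Then $K_{\tilde S}+\frac14\tilde\Delta$ is not pseudo-effective either. Run the equivariant MMP for this divisor over $\bar k$. It cannot end with a conic bundle, since $G\not\subset\PGL_2$. By Lemma~\ref{surf} it ends with a Valentiner plane, which must be the original one. So $\deg\Delta<12$.

Suppose that $\Delta=\{f=0\}$ is the Wiman sextic. The residue of $\alpha$ is an \'etale double cover of $\Delta$. If it is geometrically connected, then over $\bar k$ the threefold $X_C$ is birational to a standard conic bundle over $\P^2$ with discriminant $\Delta$. This is irrational by \cite{Be77}. Otherwise the residue is a non-square $a\in k$, and $\alpha-(a,f)\in\mathrm{Br}(k)$. Pass to the function field of a Severi--Brauer variety of this class. There $a$ is still not a square and $\alpha=(a,f)$, contrary to Theorem~\ref{irr}.

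Hence $\Delta=\varnothing$ and $\alpha\in\mathrm{Br}(k)$. The $k$-points of $X_C$ are dense, so $\alpha=0$.
\end{proof}

\begin{lemma}\label{many}
The isomorphism classes of conics $C$ over $\KK$ with $C(\LL)\ne\varnothing$ form a set of cardinality $|k|$.
\end{lemma}

\begin{proof}
The cardinality is at most $|\KK|=|k|$. For the lower bound we use the completion of a square, as in Mestre's constructions. Put $\KK_6=\LL^{\A_5}$. Write the minimal polynomial of a primitive element $\theta\in\KK_6$ as $g^2-r$, where $g$ is a monic cubic and $\deg r\le2$. The conic $y^2=r(x)$ has the $\LL$-point $(\theta,g(\theta))$.

Let $\tau\in G$ have order $4$. The preimages of general hyperplane sections of $\P^2/\langle\tau\rangle$ give $|k|$ valuations $v$ of $\KK$ that are unramified in $\LL$, with decomposition group $\langle\tau\rangle$. A given conic is ramified at finitely many of them. So it suffices to find, for each $v$, a conic as above that is ramified at $v$.

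Since $\tau$ has cycle type $(4,2)$, the algebra $\KK_6\otimes\KK_v$ is cubic over an unramified quadratic extension $\KK_v(\sqrt a)$. A general element of relative trace zero has characteristic polynomial $g+\sqrt a\,\ell$, where $g,\ell\in\KK_v[x]$, $\deg\ell=1$, and $g^2-a\ell^2$ is separable. Let $\varpi$ be a uniformizer. For large odd $n$, the polynomial $g^2-a\ell^2-\varpi^n$ also defines $\KK_6\otimes\KK_v$, by Krasner's lemma. Its conic $y^2=a\ell^2+\varpi^n$ has the ramified class $(a,\varpi)$. It remains to approximate a root of this polynomial by an element $\theta\in\KK_6$.
\end{proof}

\section{Galois descent}\label{s:descent}

Suppose that $G$ has trivial centralizer in the automorphism group of a $G$-variety over $\bar k$. Then this $G$-variety has at most one $k$-form, and on such a form the whole normalizer of $G$ in the automorphism group is defined over $k$. This applies to the Valentiner planes, to $\P^3$, to the hypersurfaces in $\P(W)$, and to $\F$. The normalizer is $\SS_6$ for $\P^3$, $\mathcal Q$, $\mathcal S$ and $X_t$. For $\F$ it is $\PGL_2(\mathbb F_9)$, which exchanges the two projections (see \cite[\S2.2]{Fu}).

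\begin{lemma}\label{forms}
The quadric $\mathcal Q$ is $k$-rational if and only if $s(k)\le4$. The same holds for $\F$ when $\sqrt5\in k$. Each of $\mathcal P$ and $X_{1/6}$ is $k$-rational if and only if $(-1,-3)_k$ splits.
\end{lemma}

\begin{proof}
The varieties $\mathcal Q$, $\F$ and $\mathcal P$ are projective homogeneous, so they are rational exactly when they have a $k$-point. The form $p_2$ on $W$ is similar to $\langle1,3,1,3,3\rangle$. The trace form of the Hermitian form defining $\F$ is similar to $\langle1,3\rangle\otimes\langle1,b,c\rangle$, with $b,c\in\Q(\sqrt5)$ totally positive. Both are neighbours of totally definite three-fold Pfister forms. By the Hasse--Minkowski theorem, these Pfister forms are sums of eight squares. So both forms are isotropic over $k$ exactly when $s(k)\le7$, that is, when $s(k)\le4$.

The subform $\langle1,3,1,3\rangle$ is the norm form of $(-1,-3)$. A ruling of the corresponding quadric surface is a twisted line in $\mathcal P$, isomorphic to the conic of this algebra. So $\mathcal P$ has Brauer class $(-1,-3)$.

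Finally, take a subgroup $\A_5\subset G$ that is irreducible on $W$. Each of its five subgroups $\A_4$ preserves exactly two lines in $\P^3=\mathcal P_\C$. The quartics through these ten lines give an $\A_5$-equivariant birational map $\P^3\dasharrow X_{1/6}$ (see \cite[\S\S3 and~6]{CS16}). The union of the lines is Galois invariant, so this subsystem of $|-K_{\mathcal P}|$ is defined over $\Q$. Its image is an $\A_5$-equivariant $\Q$-form of $X_{1/6}$. Such a form is unique, since $\A_5$ has trivial centralizer in $\PGL_5$. Hence $X_{1/6}$ is birational to $\mathcal P$ over $\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be a $k$-rational $G$-threefold, and let $\mathcal N$ be the normalizer of $G$ in $\mathrm{Bir}(X)$. We go through the cases of Corollary~\ref{list} for $X_{\bar k}$. They are mutually exclusive by the rigidity results in Section~\ref{s:links}. The Galois group acts with finite orbits on the equivariant models of $\bar k(X)$, and a fixed Fano model descends to $k$.

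Suppose that $X_{\bar k}$ is $G$-birational to $\mathcal Q$, $\mathcal S$, $X_{1/2}$ or $X_{1/6}$. By superrigidity this model is unique. So $X$ is $G$-birational to its unique $k$-form, and $\mathcal N=\SS_6$. The cubic $\mathcal S$ is rational by projection from a node. The other three cases are decided by Corollary~\ref{burk} and Lemma~\ref{forms}.

Suppose that $X_{\bar k}$ is $G$-birational to $\P^3$. By \cite[\S4]{CS14}, exactly two links start from $\P^3$. Each blows up an orbit of six lines, passes through a nodal quartic, which is $X_{7/10}$ by \cite{CS16}, and returns to $\P^3$. The models isomorphic to $\P^3$ and these links form an infinite chain, whose barycentric subdivision is the Bass--Serre tree of $\SS_6*_{\A_6}\SS_6$. The Galois group fixes a vertex of this chain or inverts an edge.

Assume that it inverts an edge. Then $X$ is birational to a nodal quartic over $k$. The class group of this quartic over $\bar k$ is spanned rationally by the hyperplane class $H$ and the six exceptional divisors $E_i$ of one contraction. The exceptional divisors of the other contraction have classes $3H-E_i$, by \cite[(4.6)]{CS14}. An inverting Galois element commutes with $G$, so it sends $E_i$ to $3H-E_i$. Thus the quartic is $\Q$-factorial over $k$. Such a nodal quartic is birationally rigid over $k$, by \cite[Theorem~5]{Me} as completed in \cite{Shr}. This contradicts rationality.

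So a vertex is fixed, and $X$ is $G$-birational to $\mathcal P$, to which Lemma~\ref{forms} applies. A standard subgroup $\A_5$ preserves one line in each of the two orbits. It acts on them by two projective representations that are exchanged by $\sqrt5\mapsto-\sqrt5$. If $\sqrt5\in k$, both links are defined over $k$, and $\mathcal N=\SS_6*_{\A_6}\SS_6$. Otherwise the Galois group exchanges them. Then the fixed vertex is unique, and $\mathcal N=\SS_6$.

Finally, suppose that $X_{\bar k}$ is $G$-birational to a conic bundle. The Galois group fixes a vertex or inverts an edge of the tree $\mathcal T$ from Theorem~\ref{tree}. A fixed vertex gives a $k$-form of a Valentiner plane, which exists only if $k_0\subset k$.

If $k_0\not\subset k$, then an edge is inverted, and its midpoint is the only fixed point of $\mathcal T$. So $X$ is $G$-birational to a $k$-form of the flag variety, and $\mathcal N=\PGL_2(\mathbb F_9)$. The vector fields on this form give the representation $\mathbf8$ or $\mathbf8'$, whose character field is $\Q(\sqrt5)$. Hence $\sqrt5\in k$ and $\sqrt{-3}\notin k$. By uniqueness the form is $\F$, up to $\Aut(G)$, and Lemma~\ref{forms} applies.

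Now let $k_0\subset k$. Both projections of $\F$ are defined over $k$, so no edge is inverted. Thus a vertex is fixed, and up to $\Aut(G)$ the threefold $X$ is $G$-birational to some $X_C$. By Lemma~\ref{XC}, rationality means that $C(\LL)\ne\varnothing$. A fixed edge at this vertex is a model $\P(T_{\P^2})$ over $k$. Since $T_{\P^2}$ is $G$-linearized, Hilbert's Theorem~90 shows that such an edge exists if and only if $C\cong\P^1_\KK$.

If $C(\KK)=\varnothing$, the fixed vertex is therefore unique. So any conjugating map preserves the fibration. It acts on the base by an element of $G$, because $G$ is its own normalizer in $\Cr_2$. Hence the conjugacy class determines $C$. An element of $\mathcal N$ that acts trivially on the base commutes with $G$, so $\mathcal N=G\times\Aut_\KK(C)$. By Lemma~\ref{many}, there are $|k|$ such classes.

If $C\cong\P^1_\KK$, consider the action of $\mathcal N$ on the fixed subtree of $\mathcal T$. By the same argument, each vertex has stabilizer isomorphic to $G\times\PGL_2(\KK)$. This group is transitive on the adjacent fixed edges. An edge has stabilizer $\PGL_2(\mathbb F_9)$, which inverts it, and an oriented edge has stabilizer $G$. By Bass--Serre theory,
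$$\mathcal N\cong\big(\A_6\times\PGL_2(\KK)\big)*_{\A_6}\PGL_2(\mathbb F_9).\qedhere$$
\end{proof}

\end{document}
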